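\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb, amsmath, amsthm}
\newcounter{parag}
\newcommand{\sect}[1]
{\refstepcounter{parag}
\begin{center} { \bf\S\,\theparag. #1} \end{center}}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[parag]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{prf}{Proof}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\noindent{UDC 512.542}

\begin{center}\textbf{Character degrees of finite classical groups\\ and Huppert's conjecture}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Introduction}\end{center}

\textit{The degree set} $\cd(G)$ of a finite group $G$ consists of the degrees of its irreducible complex characters, taken without multiplicities. In 2000 Huppert \cite{Hup} conjectured that if $H$ is a nonabelian simple group and $\cd(G)=\cd(H)$, then $G$ is the direct product of $H$ and an abelian group. In this paper we disprove the conjecture and prove a corrected form of it for all but finitely many simple groups.

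Write $PSL^+_n=PSL_n$ and $PSL^-_n=PSU_n$. We call $H$ \textit{special} if $H=PSL^\varepsilon_n(q)$, where $q\geqslant5$ and $n=q-\varepsilon$ is a power of $2$. The first special groups are $PSL_4(5)$, $PSU_8(7)$ and $PSL_8(9)$. For special $H$, let $H.2$ be the subgroup of $PGL_n^\varepsilon(q)$ containing $H$ with index $2$. We show that $\cd(H.2)=\cd(H)$ (Theorem~\ref{t:ex}), and that these are the only simple groups of sufficiently large order for which the conjecture fails (Theorem~\ref{t:main} and Corollary~\ref{c:all}). Thus the conjecture has finitely many exceptions if and only if there are finitely many Fermat and Mersenne primes. We do not compute the bound on the order, so finitely many classical groups remain undecided.

Huppert's conjecture is the character analogue of the problem of recognizing simple groups by their element orders; see the survey \cite{Vas}. That problem has recently been solved \cite{GSV}. The solution relies on a description of element orders, which for symplectic and orthogonal groups was obtained by Buturlakin \cite{But} from the structure of reductive subgroups of maximal rank. By Lusztig's theory the same subgroups control character degrees, and they are our main tool.

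The conjecture is known for alternating groups \cite{BTZ}, for sporadic groups and exceptional groups of Lie type (see \cite{TV2}), and for several series of classical groups of small rank \cite{Hup,Wak1,Wak2,NTW}. In particular, \cite{NTW} treats $PSL_4(q)$ for $q\geqslant13$. Simple classical groups are determined by their degrees counted with multiplicities \cite{TV1}. As far as we know, the conjecture itself has not been settled for any series of classical groups of unbounded rank.

Following the scheme of \cite{Hup}, we split the problem into three: to find a nonabelian chief factor of $G$, to show that $G'$ is quasisimple, and to eliminate the center of $G'$ and outer automorphisms. The second step is usually done by inspecting maximal subgroups. We replace this by a count of conjugacy classes, which works in all ranks at once. The third step rests on a congruence for character degrees and on a comparison of orders of reductive subgroups. The special groups arise there.

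\sect{Preliminary information and results}

We use \cite{Is} for character theory and \cite{CarBook,GM,GLS} for groups of Lie type. For a finite group $X$, let $b(X)=\max\cd(X)$ and let $k(X)$ be the number of conjugacy classes. Then $b(X)^2\geqslant|X|/k(X)$, and $k(X)\leqslant k(Y)k(X/Y)$ for every normal subgroup $Y$. The $p$-part and the $p'$-part of a number $m$ are denoted by $m_p$ and $m_{p'}$.

Let $S=\widehat S/Z(\widehat S)$ be a simple group of Lie type in characteristic $p$, where $\widehat S$ is the fixed point group of a Frobenius map $\sigma$ of a simply connected simple algebraic group. Let $r$ be the rank of this algebraic group, $N$ the number of its positive roots, and $q$ the absolute value of the eigenvalues of $\sigma$ on the weight lattice. Put $Q=Q_S=q^r$.

The letters $c$ and $C$ stand for positive absolute constants, which may change from line to line. We say that $S$ is \textit{large} if $Q$, or equivalently $|S|$, exceeds a suitable absolute constant. A quantity is \textit{negligible} if it is at most $(\log Q)^C$. For example, $r$ and $\log|S|$ are negligible.

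\begin{lemma}\label{l:gen} Let $S$ be large.
\begin{itemize}
\item[$1)$] $\widehat S$ is the universal cover of $S$, and $|S|_p=q^N$. The numbers $|Z(\widehat S)|$, $|\Out S|$, $|S|/(q^{2N}Q)$ and $q^{2N}Q/|S|$ are negligible.
\item[$2)$] $k(\widehat S)\leqslant CQ$ {\rm\cite{FG}}, and $b(S)/q^N$ is negligible {\rm\cite{LMT}}.
\item[$3)$] Every nontrivial degree of $\widehat S$ is at least $Q^c$ {\rm\cite{LaSe}}. The least nontrivial degree of $S$ is at most $Q^C$.
\item[$4)$] $S$ has a block of defect zero for every prime {\rm(}Michler and Willems, see {\rm\cite{GO})}. So $|S|$ is the least common multiple of $\cd(S)$.
\item[$5)$] The Steinberg character has degree $q^N$ and extends to $\Aut S$ {\rm\cite{Feit}}. No proper multiple of $q^N$ lies in $\cd(S)$.
\end{itemize}
\end{lemma}

Let $x$ and $e$ be integers, $|x|\geqslant2$, $e\geqslant3$. A prime is \textit{primitive} for $(x,e)$ if $x$ has order $e$ modulo this prime. Let $\Phi_e$ be the $e$th cyclotomic polynomial, and let $\Phi^*_e(x)$ be the largest divisor of $\Phi_e(x)$ composed of primitive primes. The next lemma consists of Zsigmondy's theorem and standard properties of $\Phi_e$.

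\begin{lemma}\label{l:zs} $1)$ A primitive prime $\ell$ exists unless $(x,e)=(2,6)$ or $(-2,3)$. It divides $\Phi_j(x)$ only if $j=e\ell^i$ with $i\geqslant0$. Hence, if $P$ and $P'$ are products of cyclotomic polynomials and $e$ is the largest index for which the multiplicities of $\Phi_e$ in them differ, then $P(x)_\ell\neq P'(x)_\ell$.

$2)$ $\Phi_e^*(x)\geqslant|x|^{\varphi(e)}/(4e)$. In particular, if $e\log|x|\geqslant c\log Q$, then $\Phi_e^*(x)/|x|$ grows faster than every power of $\log Q$.
\end{lemma}

From now on $H$ is a simple classical group with $r\geqslant3$, that is, one of the groups
$$PSL^\varepsilon_n(q)\ (n\geqslant4),\quad PSp_{2n}(q)\ (n\geqslant3),$$
$$\Omega_{2n+1}(q)\ (n\geqslant3,\ q\text{ odd}),\quad P\Omega^\delta_{2n}(q)\ (n\geqslant4).$$
The symbols $p$, $q$, $r$, $N$, $Q$ refer to $H$, and $d=|Z(\widehat H)|$. Put $x=\varepsilon q$ for $PSL_n^\varepsilon(q)$ and $x=q$ otherwise.

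Let $H^*$ be the finite group of adjoint type dual to $\widehat H$, and let $H_0^*=O^{p'}(H^*)$. For a semisimple $s\in H^*$, let $R(s)$ be the group of rational points of the connected centralizer of $s$. It is a reductive subgroup of maximal rank. Let $N(s)$ be the number of its positive roots. Then $|R(s)|_{p'}=P_s(q)$, where $P_s$ is a product of cyclotomic polynomials and has degree $r+N(s)$. Put
$$a(s)=|C_{H^*}(s):R(s)|,\qquad D(s)=\frac{|H^*|_{p'}}{a(s)P_s(q)}.$$
The set $\Irr(\widehat H)$ is the disjoint union of the Lusztig series $\mathcal E(s)$, one for each class of semisimple elements.

\begin{lemma}{\rm(see \cite[Chapter 2]{GM}, \cite{Mal})}\label{l:lus}
\begin{itemize}
\item[$1)$] The characters in $\mathcal E(s)$ have degrees $D(s)\psi(1)$, where $\psi$ runs through the irreducible characters of $C_{H^*}(s)$ lying over unipotent characters of $R(s)$.
\item[$2)$] Exactly $a(s)$ of them correspond to the trivial character of $R(s)$. These \emph{semisimple} characters have degree $D(s)$. They form one orbit of the group of outer diagonal automorphisms, which is abelian of order $d$.
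\item[$3)$] There is an isomorphism $H^*/H_0^*\to\Irr(Z(\widehat H))$ taking the coset of $s$ to the central character of the members of $\mathcal E(s)$.
\item[$4)$] Nontrivial unipotent characters of $R(s)$ have degrees divisible by $p$, unless $H=Sp_{2n}(2)$. In that case the exceptions for $s=1$ have degrees $(2^n\pm1)(2^{n-1}\pm1)/j$, $j\in\{1,3\}$.
\end{itemize}
\end{lemma}

So if $d>1$, all characters of $\widehat H$ of $p'$-degree are semisimple, and the $p'$-degrees of $H$ are the numbers $D(s)$ with $s\in H_0^*$.

The groups $R(s)$ were described by Carter \cite{Car}; see also \cite[\S\S\,2,\,3]{But}. The linear and unitary case is recalled in \S\,2. In the other cases $R(s)$ has the same order polynomial as a direct product of total rank $n$. This product consists of \textit{linear factors} $GL_j(q^k)$ and $GU_j(q^k)$, each of rank $jk$, and of a \textit{classical part}
$$\begin{array}{ll}
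SO_{2a+1}(q)\times SO^\pm_{2b}(q)&\text{for }H=PSp_{2n}(q),\\[2pt]
Sp_{2a}(q)\times Sp_{2b}(q)\ \text{ or }\ Sp_{2a}(q^2)&\text{for }H=\Omega_{2n+1}(q),\\[2pt]
SO^\pm_{2a}(q)\times SO^\pm_{2b}(q)\ \text{ or }\ SO^\pm_{2a}(q^2)&\text{for }H=P\Omega^\delta_{2n}(q).
\end{array}$$

Suppose that $H$ is orthogonal and $q$ is odd. Then $s$ is represented by a similarity of a symplectic or orthogonal space. Put $\eta(s)=1$ if its multiplier is a square, and $\eta(s)=-1$ otherwise. This homomorphism is trivial on $H_0^*$. Dividing the similarity by a square root of the multiplier, we obtain an isometry $\bar s$ over $\overline F_p$, defined up to sign. The classical part comes from the eigenspaces of $\bar s$ for $1$ and $-1$. It is a product of two groups over $GF(q)$ if $\eta(s)=1$, and a group over $GF(q^2)$ if $\eta(s)=-1$.

\begin{lemma}{\rm\cite{MZ,TZ}}\label{l:small} Let $H$ be large.
\begin{itemize}
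\item[$1)$] Suppose that $\cd(H)$ contains a prime power other than $1$ and $q^N$. Then this number is prime to $p$ and at most $2Q$, and $H$ is linear or unitary with $n\geqslant5$, or symplectic with $q$ odd. These groups have at most two nontrivial degrees below $Q^{4/3}$.
\item[$2)$] For odd $q$, the nontrivial irreducible characters of $Sp_{2n}(q)$ of degree at most $q^n$ are two of degree $(q^n-1)/2$ and two of degree $(q^n+1)/2$. The diagonal automorphism interchanges the members of each pair, and exactly one pair is trivial on the center.
\item[$3)$] For odd $q$, the nontrivial degrees of $Spin_{2n+1}(q)$ are at least $cq^{2n-2}$.
\end{itemize}
\end{lemma}

\sect{Degrees of linear and unitary groups}

In this section $H=PSL_n^\varepsilon(q)$, so $H^*=PGL_n^\varepsilon(q)$ and $d=(n,x-1)$. Let $Z=\{y\in\overline F_p^{\,*}: y^x=y\}$. This is a cyclic group of order $|x-1|=q-\varepsilon$. The orbits of the map $y\mapsto y^x$ on $\overline F_p^{\,*}$ are called \textit{cycles}.

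The semisimple classes of $GL_n^\varepsilon(q)$ correspond to the multisets $\Lambda$ of $n$ eigenvalues that are unions of cycles. We use the same letter for a matrix and for its image in $H^*$. The coset of $s$ modulo $H_0^*$ is given by the image of $\det s$ in $Z/Z^d$, and $a(s)$ is the number of $z\in Z$ with $z\Lambda=\Lambda$.

To a cycle of length $k$ occurring in $\Lambda$ with multiplicity $j$ we attach the \textit{entries} $k,2k,\dots,jk$. The last of them is a \textit{top} entry. The top entries of $s$ add up to $n$, and
\begin{equation}\label{e:A}
|x-1|\,P_s(q)=\prod|x^i-1|,
\end{equation}
where $i$ runs through all entries of $s$.

\begin{theorem}\label{t:ex} Let $H=PSL_n^\varepsilon(q)$, where $q\geqslant5$ and $n=q-\varepsilon$ is a power of $2$. Then $\cd(H.2)=\cd(H)$. In particular, Huppert's conjecture fails for $H$.
\end{theorem}

\begin{prf} Here $|Z|=n$. The irreducible characters of $PGL_n^\varepsilon(q)$ are the characters of $GL^\varepsilon_n(q)$ in the series of matrices $s$ with $\det s=1$. The linear ones correspond to the scalars $z\in Z$. Multiplication by such a character maps the series of $s$ onto that of $zs$ and takes the semisimple character to the semisimple character.

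Let $\chi\in\Irr(PGL_n^\varepsilon(q))$ be fixed by exactly $t$ linear characters. The quotient by $H$ is cyclic of $2$-power order $n$. So the restrictions of $\chi$ to $H$ and to $H.2$ are sums of $t$ and of $\min\{t,n/2\}$ conjugate irreducible characters respectively. The characters with $t<n$ therefore give the same set $\mathcal D$ of degrees for both groups.

Let $t=n$. Then the eigenvalues of $s$ are the roots of an equation $y^n=\mu$, and $\det s=1$ gives $\mu=-1$. Thus $y^x=-y$ for every eigenvalue $y$, so $\Lambda$ consists of $n/2$ distinct cycles of length $2$ and
$$\chi(1)=\Delta=|GL_n^\varepsilon(q)|_{p'}/(q^2-1)^{n/2}.$$
Hence $\cd(H)=\mathcal D\cup\{\Delta/n\}$ and $\cd(H.2)=\mathcal D\cup\{2\Delta/n\}$. We show that both $\Delta/n$ and $2\Delta/n$ lie in $\mathcal D$.

For $\nu\in Z$, the equation $y^{1+x}=\nu$ has $q+\varepsilon\geqslant6$ solutions, and at most two of them lie in $Z$. So there is a cycle of length $2$ with product $\nu$. Choose $n/2-1$ such cycles with distinct products $1,\nu_1^{\pm1},\dots,\nu_{n/4-1}^{\pm1}$, and add the eigenvalue $1$ with multiplicity $2$. The resulting matrix has determinant $1$, and its semisimple character has $t=1$. Since $|GL_2^\varepsilon(q)|_{p'}=n(q^2-1)$, the degree of this character is $\Delta/n$.

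Now let $y$ have order $q+\varepsilon$. Then $y^x=y^{-1}$, and $y^2\notin Z$ because $y^2$ has odd order greater than $1$. The set $yZ^2\cup y^{-1}Z^2$ consists of $n/2$ distinct cycles of length $2$. Its product is $1$, and its stabilizer in $Z$ is $Z^2$. It gives a character of degree $\Delta$ with $t=n/2$, so $2\Delta/n\in\mathcal D$. The theorem is proved.
\end{prf}

For $H=PSL_4(5)$, four characters of degree $3224$ fuse in pairs in $H.2$, and all other characters extend. Among the latter are characters of degrees $3224$ and $6448$.

The next lemma shows that the coincidence used in this proof is the only one of its kind.

\begin{lemma}\label{l:A} Let $d>1$, and let $s$ have distinct eigenvalues. Suppose that $q>5$, or that all cycles of $s$ have length at least $5$. Let $s'$ be a semisimple element such that $\gamma=P_{s'}(q)/P_s(q)$ is a quotient of two divisors of $d$. Then one of the following holds:
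\begin{itemize}
\item[$1)$] $\gamma=1$, and $s'$ has distinct eigenvalues and the same cycle lengths as $s$;
\item[$2)$] $\gamma=d=|Z|$, and the cycle structure of $s'$ is obtained from that of $s$ by replacing a cycle of length $2$ with a double eigenvalue in $Z$.
\end{itemize}
\end{lemma}

\begin{prf} Note that $x\neq2$, since $d>1$. By (\ref{e:A}) and Lemma~\ref{l:zs}, every entry $i\geqslant4$ has the same multiplicity for $s$ and $s'$. If $q>5$, this is also true for $i=3$. The entries of $s$ add up to $n$. So the sum of the entries of $s'$ exceeds that of $s$ by the sum of the non-top entries of $s'$. In particular, if the entries coincide, then $1)$ holds.

Let all cycles of $s$ have length at least $5$. The entries of $s'$ are those of $s$ and some additional entries $i\leqslant3$, each of which contributes a factor $|x^i-1|$ to $\gamma$. As $\gamma\leqslant|x-1|$, there is at most one additional entry $i$, and then $i\leqslant2$. Since $2i$ is not an entry, $i$ is a top entry. The non-top entries are then at least $5$ and add up to $i$, which is impossible. So $1)$ holds.

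Let $q>5$. Then $\gamma=|x-1|^i|x+1|^j$ with integers $i$ and $j$, where $i+j$ is the sum of the non-top entries of $s'$. If $x+1$ has an odd prime divisor, then $j=0$. Otherwise $|x+1|=2^v$ with $v\geqslant3$, and $|x-1|$ is twice an odd number greater than $1$. The odd part of $\gamma$ gives $|i|\leqslant1$, and the $2$-part gives $|i+vj|\leqslant1$. So again $j=0$. Now $i\geqslant0$ and $\gamma\leqslant d\leqslant|x-1|$. If $i=0$, we obtain $1)$. If $i=1$, the only non-top entry of $s'$ is $1$, and we obtain $2)$. The lemma is proved.
\end{prf}

We will need elements with a prescribed divisor $L$ of $d$ dividing $a(s)$. Take a cycle of length $k$ with product $\nu\in Z$. The set of all $L$th roots of its elements is called a \textit{block} $B(k,\nu)$. A block has $kL$ elements, and their product is $(-1)^{(L-1)k}\nu$. Every $y\in B(k,\nu)$ satisfies $y^{x^k}=y\,\nu^{(x-1)/L}$. Hence, if $o$ is the order of $\nu$ in $Z/Z^L$, then
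\begin{equation}\label{e:block}
B(k,\nu)\text{ consists of $L/o$ cycles of length $ko$.}
\end{equation}
If $s$ has distinct eigenvalues, then $L$ divides $a(s)$ if and only if $\Lambda$ is a disjoint union of blocks.

Let $d>1$, and let $q>5$ or $k\geqslant5$. Then $B(k,\nu)$ exists for every $\nu\in Z$. Indeed, we need a solution of $\mu^{(x^k-1)/(x-1)}=\nu$ whose cycle has length exactly $k$. For $k\geqslant3$ we take a solution whose order is divisible by a primitive prime for $(x,k)$. For $k=2$ we take a solution outside $Z$.

\sect{Tori and reductive subgroups of classical groups}

In the rest of the paper $H$ is large. Let $n_1$ be the odd number among $n-1$ and $n$, and let $n_2$ be the even one. Define indices $e_1,e_2,\dots$ as follows:
$$\begin{array}{ll}
n_1,\ n_2&\text{for }PSL_n^\varepsilon(q),\\
2n,\ 2n-2,\ n_1&\text{for }PSp_{2n}(q),\\
2n,\ 2n-2&\text{for }\Omega_{2n+1}(q)\text{ and }P\Omega^-_{2n}(q),\\
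2n-2,\ n_1&\text{for }P\Omega^+_{2n}(q).
\end{array}$$
The use of such indices goes back to \cite{MSW}. Put $z_i=\Phi^*_{e_i}(x)$. The factor $\Phi_{e_i}(x)$ occurs once in the order formula for $H$, so $\widehat H$ and $H^*$ have cyclic Hall subgroups of order $z_i$. Also $(z_i,d)=1$, and $z_i/q$ is not negligible by Lemma~\ref{l:zs}.

\begin{lemma}\label{l:zi} $1)$ For every $i$ there is $D_i\in\cd(H)$ such that $(D_i,pz_i)=1$ and $q^{N-1}/D_i$ is negligible.

$2)$ Every nontrivial $p'$-degree of $H$ is divisible by some $z_i$.
\end{lemma}

\begin{prf} $1)$ Let $s\in H_0^*$ have prime order dividing $z_i$. Then $R(s)$ contains a cyclic group of order $z_i$, and $N(s)\leqslant1$. Take $D_i=D(s)$.

$2)$ Consider a character of $p'$-degree in $\mathcal E(s)$. If $\Phi_{e_i}(x)$ does not occur in the order formula for $R(s)$, then $z_i$ divides $D(s)$. So suppose that all $\Phi_{e_i}(x)$ occur. We go through the list of groups $R(s)$.

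For linear and unitary $H$, both $n$ and $n-1$ are entries of $s$, whence $s=1$.

If $e_1=2n$, then $\Phi_{2n}$ forces $R(s)$ to have a factor of rank $n$. Unless $s=1$, this factor is $GU_j(q^k)$ with $j$ odd, or $Sp_n(q^2)$, or $SO_n^-(q^2)$, or, for $H=PSp_{2n}(q)$ with $q$ odd, $SO_{2n}^-(q)$. The first three groups do not involve $\Phi_{2n-2}$. The last one does not involve $\Phi_n$ if $n$ is odd. If $n$ is even, it gives the degree $(q^n-1)/2$, which is then a faithful degree of $Sp_{2n}(q)$ and does not lie in $\cd(H)$.

If $H=P\Omega^+_{2n}(q)$, then $\Phi_{2n-2}$ forces a factor of rank at least $n-1$. Unless $s=1$, it is $GU_j(q^k)$, $SO^-_{2n-2}(q)$ or $SO^-_{n-1}(q^2)$. None of these involves $\Phi_{n_1}$.

So $s=1$. By Lemma~\ref{l:lus}(4), the character is trivial, or $H=Sp_{2n}(2)$ and its degree is divisible by $z_1$, $z_2$ or $z_3$. The lemma is proved.
\end{prf}

Let $U$ be a cyclic subgroup of order $z_1$ in $\widehat H$. The eigenvalues on the natural module show that all nonidentity elements of $U$ are regular and have the same centralizer $\overline T$, a maximal torus. Put $T=\overline T_\sigma$, $D=|\widehat H:T|_{p'}$ and $w=|N_{\widehat H}(\overline T):T|$. Then $|T|\geqslant cQ$, $D\geqslant cq^N$ and $w\leqslant Cr^2$.

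\begin{lemma}\label{l:T} $1)$ Every character of $Z(\widehat H)$ lies under an irreducible character of $\widehat H$ of degree $D$.

$2)$ No proper multiple of $D$ lies in $\cd(H)$.

$3)$ An automorphism of $H$ fixing all irreducible characters of degree $D$ is inner-diagonal.
\end{lemma}

\begin{prf} Let $\ell$ be a prime divisor of $z_1$, and let $u\in U$ have order $\ell$.

$1)$ The group $N_{\widehat H}(\overline T)/T$ acts semiregularly on the nonidentity $\ell$-elements of $T$. So every $\theta\in\Irr(T)$ of order divisible by $\ell$ is in general position. For such $\theta$ the Deligne--Lusztig character $\pm R_T^\theta$ is irreducible of degree $D$, and its central character is the restriction of $\theta$. This restriction can be arbitrary.

$2)$ Let $\chi\in\Irr(\widehat H)$, and put $c_\theta=\langle\chi,R_T^\theta\rangle$ for $\theta\in\Irr(T)$. On regular elements of $T$ we have $\chi=\sum c_\theta\theta$ (see \cite[\S\,7.5]{CarBook}). The orthogonality relations for the $R_T^\theta$ and Bessel's inequality give $\sum c_\theta^2\leqslant w$. The generalized character $\chi-\sum c_\theta\theta$ of $U$ vanishes outside the identity, so
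$$\chi(1)\equiv\sum c_\theta\pmod{z_1},\qquad\Bigl|\sum c_\theta\Bigr|\leqslant w.$$
Similarly $D\equiv\pm w\pmod{z_1}$, because $R_T^1$ takes the value $w$ on $U\setminus\{1\}$. If $\chi(1)=jD$ with $j>1$, it follows that $z_1\leqslant(j+1)w$. But for $\chi\in\Irr(H)$ the number $j\leqslant b(H)/D$ is negligible, a contradiction.

$3)$ Let $\tau$ be a counterexample. Passing to a power, we may assume that $\tau$ has prime order modulo the inner-diagonal automorphisms. Multiplying by an inner automorphism, we may assume that $\tau$ normalizes $\overline T$ and fixes a character $\theta_0$ of $\ell$-power order that is faithful on the Sylow $\ell$-subgroup of $T$. Put $T_0=T/Z(\widehat H)$, and let $\theta$ be a character of $T_0$ of $\ell'$-order. Then $(\theta_0\theta)^\tau$ is conjugate to $\theta_0\theta$ by an element of $N_{\widehat H}(\overline T)$. This element fixes $\theta_0$ and hence lies in $T$. So $\tau$ centralizes $T_0$.

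After passing to a power once more, $\tau$ is induced either by a Frobenius map of the adjoint algebraic group with parameter at most $\sqrt q$, or by a non-inner automorphism of this algebraic group \cite[\S\,2.5]{GLS}. In the first case $q\geqslant4$ and $|T_0|\leqslant(\sqrt q+1)^r\leqslant Q^{4/5}$, contrary to $|T_0|\geqslant cQ/d$. Consider the second case.

In type $D_4$, the fixed points of $\tau$ on the torus form a group of dimension at most $3$ with a bounded number of components. So $|T_0|\leqslant Cq^3$, a contradiction. If $H$ is linear or unitary, then $u^\tau$ has the eigenvalues of $u^{-1}$. These differ from the eigenvalues of $u$, since $e_1$ is odd. If $H=P\Omega^\delta_{2n}(q)$ with $n\geqslant5$, then $\tau$ is induced by an element of $GO_{2n}(\overline F_p)$ that centralizes $u$ and lies outside the identity component. For $\delta=-$ there is no such element, as $u$ has distinct eigenvalues other than $\pm1$. For $\delta=+$ such an element centralizes the part of $\overline T$ of rank $n-1$ and inverts the remaining factor $SO_2$. The projection of $T$ on this factor has order $q+1\geqslant3$, so $\tau$ does not centralize $T_0$. The lemma is proved.
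\end{prf}

For the remainder of this section $H$ is orthogonal and $q$ is odd. Put $m=[n/2]$, and define the sign $\kappa$ by $q\equiv\kappa\pmod4$. We call $s\in H^*$ \textit{balanced} if $\bar s$ has the eigenvalues $1$ and $-1$ with multiplicity $2m$ each and, for odd $n$, the two eigenvalues $\pm\sqrt{-1}$. If $\eta(s)=1$, the classical part of $R(s)$ is
$$Sp_{2m}(q)\times Sp_{2m}(q)\quad\text{or}\quad SO^\alpha_{2m}(q)\times SO^\beta_{2m}(q),$$
and for odd $n$ there is also a linear factor of order $q-\kappa$. If $\eta(s)=-1$, the classical part is $Sp_{2m}(q^2)$ or $SO^\alpha_{2m}(q^2)$, where $\alpha=\delta$ for even $n$.

\begin{lemma}\label{l:B} $1)$ Every coset of $H_0^*$ in $H^*$ contains a balanced element $s$, and $a(s)=d$.

$2)$ Let $s$ be balanced, with $\eta(s)=1$ if $n$ is odd. If $s'$ is semisimple and $P_{s'}(q)/P_s(q)\in\{1,2,4,8,16\}$, then $P_{s'}=P_s$.

$3)$ Let $d=4$, and let $s$ be balanced. If $a(s')=4$ and $N(s')=N(s)$, then $s'$ is balanced.
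\end{lemma}

\begin{prf} $1)$ The component group of the centralizer of an element of the adjoint group is identified with the group of those central $z$ of the simply connected group for which $z\tilde s$ is conjugate to the preimage $\tilde s$. In the symplectic group it has order $2$ if and only if $\bar s$ is conjugate to $-\bar s$. In type $D_n$ it has order $4$ if and only if, in addition, both $1$ and $-1$ are eigenvalues. For a balanced element it is therefore the whole center, so $a(s)=d$. Moreover, for every central $z$ the class of $\tilde s$ is invariant under the map $y\mapsto z^{-1}y^\sigma$. By the Lang--Steinberg theorem this map has a fixed point in the class. Its image lies in the coset of $H^*_0$ determined by $z$.

$2)$ By Lemma~\ref{l:zs}, $P_{s'}(t)/P_s(t)=(t-1)^i(t+1)^j$ for some integers $i$ and $j$, where $|i|,|j|\leqslant n$. Let $q>17$. One of the numbers $q\pm1$ has an odd prime divisor, so its exponent is zero. The other one exceeds $16$, so its exponent is zero too.

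Let $q\leqslant17$, so that $n$ is large. We have $N(s')=N(s)+i+j=n^2/2+O(n)$. If $e>n/2$ is odd, then neither $\Phi_e$ nor $\Phi_{2e}$ divides $P_s$, and the same is true of $P_{s'}$. Hence every linear factor of $R(s')$ has dimension at most $n/2+2$, and every symplectic or orthogonal factor over $GF(q)$ has rank at most $n/2+3$. If the linear factors have total rank $v$, this gives
$$N(s')\leqslant(n-v)(n/2+3)+v(n/4+1),$$
so $v\leqslant C$. Thus the classical part of $R(s')$ consists of two factors of rank $n/2+O(1)$, or of one factor over $GF(q^2)$ of rank $n+O(1)$.

Write $P_s$ and $P_{s'}$ as products of integer powers of the binomials $t^e-1$. The exponents agree for $e\geqslant3$, and for $e>C$ they come from the classical parts alone. The exponents with $e\equiv2\pmod4$ and $C<e<n/4$ show whether the part is defined over $GF(q)$ or over $GF(q^2)$. The factor $Sp_{2a}(q)$ contributes $\prod_{l\leqslant a}(t^{2l}-1)$. The factor $SO^\pm_{2a}(q)$ contributes $(t^a-1)^{\pm1}\prod_l(t^{2l}-1)$, where $l\leqslant a-1$ for the sign $+$ and $l\leqslant a$ for the sign $-$. Over $GF(q^2)$ we replace $t$ by $t^2$. So the exponents with $e>C$ determine the ranks and signs of the factors, and the two classical parts coincide.

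This completes the proof for even $n$. For odd $n$, the remaining factor of $R(s')$ has order $q\pm\kappa$. The ratio $(q+\kappa)/(q-\kappa)$ is a power of $2$ only for $q=3$, and then it equals $1/2$. So this factor has order $q-\kappa$.

$3)$ By the proof of $1)$, the isometry $\bar s'$ has the eigenvalues $1$ and $-1$ with the same multiplicity $2a$, where $1\leqslant a\leqslant m$. Hence
$$N(s')\leqslant2a(a-1)+(n-2a)(n-2a-1)/2.$$
The right-hand side is convex in $a$. It equals $N(s)=2m(m-1)$ for $a=m$ and is smaller for $a=1$. So $a=m$, and $s'$ is balanced. The lemma is proved.
\end{prf}

\sect{The commutator subgroup}

The following lemma will show that a noncentral chief factor below a large simple section produces a degree that is too big.

\begin{lemma}\label{l:count} Let $S$ be a large simple group of Lie type in characteristic $v$, and let $X$ be a perfect central extension of $S$. Let $V$ be a nontrivial abelian normal subgroup of a finite group $E$ such that $E/V\simeq X$ and $C_V(X)=1$. Then $|E|/k(E)\geqslant|S|_v^2\,Q_S^{\,c}$.
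\end{lemma}

\begin{prf} The coset of $V$ corresponding to $g\in X$ splits into $|C_V(g)|$ orbits under conjugation by $V$. Hence
\begin{equation}\label{e:k}
k(E)/|V|\leqslant\sum_g|V:C_V(g)|^{-1},
\end{equation}
where $g$ runs through representatives of the classes of $X$. Call $g$ \textit{small} if the class of its image in $S$ has fewer than $|S|^\xi$ elements. We claim that for a suitable absolute constant $\xi>0$ there are at most $Q_S^{1/2}$ classes of small elements.

Let $S$ be a classical group of large dimension $m$ over the field of order $u$. For an element $g$ of the corresponding matrix group, let $j$ be the least codimension of an eigenspace of $g$. The class of $g$ has at least $|S|^{cj/m}$ elements (see \cite{LT}). So $j\leqslant C\xi m$ if $g$ is small. Such an element acts as a scalar on an invariant direct summand of codimension at most $2j$, which can be taken nondegenerate if there is a form. By \cite{FG}, applied to classical groups of dimension at most $2j$, these elements fall into at most $u^{C(\xi m+1)}$ classes, in $X$ as well. This proves the claim if $\xi$ is small enough and $m$ exceeds a suitable constant. The remaining groups have bounded rank. For them, after decreasing $\xi$, only the central elements are small, and the claim follows.

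Let $g$ be not small. By \cite[Theorem 1.1]{LiSh}, every element of $S$ is a product of at most $C/\xi$ conjugates of the image of $g$. Since $S$ is $2$-generated and $X$ is perfect, a bounded number of conjugates of $g$ generate $X$. As $C_V(X)=1$, we obtain $|V:C_V(g)|\geqslant|V|^c$. Also $|V|\geqslant Q_S^{\,c}$ by Lemma~\ref{l:gen}(3), applied to the permutation character of $X$ on $V$. So the sum in (\ref{e:k}) is at most $Q_S^{1/2}+CQ_S^{1-c}$. Comparing this with the value of $|S|$ in Lemma~\ref{l:gen}(1), we obtain the assertion.
\end{prf}

From now on $G$ is a finite group with $\cd(G)=\cd(H)$.

\begin{lemma}\label{l:nonsolv} The group $G$ is not solvable.
\end{lemma}

\begin{prf} Assume the contrary, and let $G/M$ be a minimal nonabelian quotient. By \cite[Lemma 12.3]{Is}, it is an $\ell$-group for some prime $\ell$, or a Frobenius group with abelian complement and elementary abelian kernel $F/M$ of order $\ell^a$.

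In the first case, let $\beta\in\Irr(G/M)$ be nonlinear. If $\chi\in\Irr(G)$ has $\ell'$-degree, then $\chi_M$ is irreducible, and $\chi\beta$ is irreducible by Gallagher's theorem. If $\ell\neq p$, take $\chi(1)=q^N$. If $\ell=p$, then $\beta(1)=q^N$ by Lemma~\ref{l:small}(1), and we take $\chi(1)=D_1$. In both cases we obtain a proper multiple of $q^N$, a contradiction.

In the second case $f=|G:F|$ is a nontrivial degree of $G$ dividing $\ell^a-1$. Apply \cite[Theorem 12.4]{Is} to a constituent of $\chi_F$, where $\chi\in\Irr(G)$. It shows that either $\ell^a$ divides $\chi(1)^2$, or some degree of $G$ is a common multiple of $f$ and $\chi(1)$.

Let $\ell=p$. Then some $z_i$ divides $f$ by Lemma~\ref{l:zi}. Taking $\chi(1)=D_i$, we find that $z_iD_i\leqslant b(H)$. So $z_i/q$ is negligible, which is false.

Let $\ell\neq p$. Taking $\chi(1)=q^N$, we find that $f$ divides $q^N$, so $f=q^N$. Hence $\ell^a$ divides $\chi(1)^2$ whenever $\chi(1)\neq1,q^N$, and for these characters $\chi(1)_{p'}>q^{N/2}$. However, $H$ has a unipotent character whose degree, according to the type of $H$, is
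$$\frac{q\,|x^{n-1}-1|}{q-\varepsilon},\qquad\frac{q(q^n-1)(q^{n-1}-1)}{2(q+1)},\qquad\frac{q(q^n-\delta)(q^{n-2}+\delta)}{q^2-1}.$$
The $p'$-part of this degree is at most $Cq^{n-2}$, $Cq^{2n-2}$ and $Cq^{2n-4}$ respectively. This is less than $q^{N/2}$ for large $H$. The lemma is proved.
\end{prf}

Let $K$ be the last term of the derived series of $G$, and let $K/M$ be a chief factor of $G$. Then $K/M\simeq S^k$ for a nonabelian simple group $S$.

\begin{lemma}\label{l:chief} The group $S$ is of Lie type in characteristic $p$. Moreover, $|S|_p^k=q^N$, $|S|^k$ divides $|H|$, $Q_S\geqslant Q^c$ and $k\leqslant C$. Also $K=G'$, and $M$ is solvable.
\end{lemma}

\begin{prf} Since $2^k\leqslant b(S)^k\leqslant b(H)$, the numbers $k$ and $\log b(S)$ are negligible. Let $\theta$ be a nontrivial irreducible character of $S$ of least degree. Over $\theta\times1\times\dots\times1$ there is an irreducible character of $G/M$ of degree at most $k\,\theta(1)|\Out S|$. So this number is at least $Q^c$. If $S$ were sporadic, or of bounded order, or alternating of degree $m$, this number would be negligible, because $b(Alt_m)\geqslant2^{cm}$. Thus $S$ is of Lie type in some characteristic $v$, and $Q_S\geqslant Q^c$ by Lemma~\ref{l:gen}.

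The product of the Steinberg characters of the $k$ factors extends to $G/M$ \cite[Lemma 5]{BCLP}. So $|S|_v^k\in\cd(H)$. Suppose that $v\neq p$. By Lemma~\ref{l:small}(1) we have $Q_S^k\leqslant|S|_v^k\leqslant2Q$, and so $k\leqslant C$. All degrees of $G/C_G(K/M)$ are at most $b(S)^k|\Out(S^k)|$, which is less than $Q^{4/3}$. By the same lemma, this group has at most three degrees. Then it is solvable \cite[Theorem 12.15]{Is}, a contradiction. So $v=p$ and $|S|_p^k=q^N$.

By Gallagher's theorem and Lemma~\ref{l:gen}(5), $G/K$ is abelian, that is, $K=G'$. The argument so far applies to every nonabelian chief factor of $G$. So there is no such factor inside $M$, and $M$ is solvable.

Every degree of $S^k$ divides a degree of $H$. By Lemma~\ref{l:gen}(4), $|S|^k$ divides $|H|$. Comparing the orders with the help of Lemma~\ref{l:gen}(1), we obtain $Q_S^{k/2}\leqslant Q^2$, whence $k\leqslant C$. The lemma is proved.
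\end{prf}

Thus $Q^c\leqslant Q_S\leqslant Q^C$, and the word ``negligible'' has the same meaning for $S$ and $H$.

\begin{lemma}\label{l:central} We have $M=Z(K)$, and the integer $|H|/|S|^k$ is negligible.
\end{lemma}

\begin{prf} Suppose that $M_1=[M,K]\neq1$, and let $V=M_1/M_2$ be a chief factor of $K$. It is abelian. It is not central, since in the perfect group $K/M_2$ the second center coincides with the center. The group $K/M_1$ is a central product of $k$ perfect central extensions of $S$. One of them, say $X$, acts nontrivially on $V$, and then $C_V(X)=1$. Let $E$ be the preimage of $X$ in $\overline K=K/M_2$. The group $\overline K/E$ maps onto $S^{k-1}$. By Lemma~\ref{l:count},
$$b(G)^2\geqslant\frac{|\overline K|}{k(\overline K)}\geqslant\frac{|E|}{k(E)}\Bigl(\frac{|S|}{k(S)}\Bigr)^{k-1}\geqslant\frac{q^{2N}Q^c}{(\log Q)^C}>b(H)^2.$$
This contradiction shows that $M=Z(K)$.

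Put $Y=C_G(K)$. Then $G/KY$ embeds in $\Out(S^k)$ and so has negligible order. Since $Y'\leqslant Y\cap K\leqslant Z(Y)$, the group $Y$ is nilpotent, and all its degrees divide $b(Y)$. Let $\lambda\in\Irr(Z(K))$. There are at most $k(S)^k$ irreducible characters of $K$ over $\lambda$, and the squares of their degrees add up to $|S|^k$. So one of them has degree at least $q^N/(\log Q)^C$. Its product with any irreducible character of $Y$ over $\lambda$ is an irreducible character of $KY$. Hence $b(Y)$ is negligible.

Every degree of $G$ divides $|S|^k\,b(Y)\,|G:KY|$. By Lemma~\ref{l:gen}(4), so does $|H|$. The lemma is proved.
\end{prf}

\begin{prop}\label{p:quasi} The group $K=G'$ is quasisimple, and $K/Z(K)\simeq H$.
\end{prop}

\begin{prf} We use Artin's invariants, as in \cite{KLST}. Write the order formula for $\widehat S$ as a polynomial in $p$. Let $i_1(S)>i_2(S)$ be the two largest indices of cyclotomic polynomials dividing it. If $l$ is the rank of the $BN$-pair of $S$, then $\log_p|S|_p=l\,i_1(S)/2$. The values of $y=i_1/(i_1-i_2)$ for $l\geqslant2$ are as follows.
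\begin{center}
\begin{tabular}{c|c|c|c|c|c}
type&$A_l$, ${}^2D_{l+1}$&${}^2A_{2l}$&$B_l$, $C_l$&${}^2A_{2l-1}$ $(l\geqslant3)$&$D_l$ $(l\geqslant4)$\\ \hline
$y$&$l+1$&$l+1/2$&$l$&$l-1/2$&$l-1$
\end{tabular}

\medskip
\begin{tabular}{c|c|c|c|c|c}
type&$G_2$, ${}^3D_4$, ${}^2F_4$&$F_4$, ${}^2E_6$&$E_6$&$E_7$&$E_8$\\ \hline
$l$&$2$&$4$&$6$&$7$&$8$\\
$y$&$\leqslant2$&$3$&$4$&$9/2$&$5$
\end{tabular}
\end{center}
Here ${}^2A_3$ is regarded as ${}^2D_3$. For $H$ we have $l\geqslant2$ and $y\geqslant5/2$. Also $i_2(H)\geqslant3$ and $i_2(H)\log p\geqslant c\log Q$.

Since $|S|$ divides $|H|$, Lemma~\ref{l:zs}(1) shows that every index $e\geqslant i_2(H)$ of $S$ is an index of $H$. Conversely, if $e$ is $i_1(H)$ or $i_2(H)$, then $\Phi_e^*(p)$ divides $|H|$ and is not negligible. By Lemma~\ref{l:central}, some primitive prime for $(p,e)$ divides $|S|$. So $e$ is an index of $S$. Thus $i_1(S)=i_1(H)$ and $i_2(S)=i_2(H)$.

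The factor $\Phi_{i_1}(p)$ occurs once in the order formula for $H$, and a primitive prime for $(p,i_1)$ does not divide $|Z(\widehat S)|$. As $|S|^k$ divides $|H|$, we obtain $k=1$. So $S$ and $H$ have the same values of $l$ and $y$. By the tables, either $S\simeq H$, or their types form one of the pairs
$$\{A_l,{}^2D_{l+1}\},\quad\{D_4,F_4\},\quad\{D_4,{}^2E_6\},\quad\{B_l,C_l\},$$
with $q$ odd in the last case.

By Lemmas~\ref{l:gen}(1) and \ref{l:central}, both $Q/Q_S$ and $Q_S/Q$ are negligible. For the first pair, the numbers $Q$ and $Q_S$ are $u^{2l}$ and $u^{l+1}$ in some order, for some $u$. For the next two pairs, $Q=Q_S^2$. So these three pairs do not occur.

If $S=PSp_{2n}(q)$ and $H=\Omega_{2n+1}(q)$, then $G$ has a nontrivial degree at most $q^n|\Out S|$, contrary to Lemma~\ref{l:small}(3). If $S=\Omega_{2n+1}(q)$ and $H=PSp_{2n}(q)$, then $G$ has a degree $(q^n\pm1)/2$. The corresponding character is nontrivial on $G'=K$, which contradicts the same assertion. The proposition is proved.
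\end{prf}

\sect{Groups with the degree set of a simple group}

By Proposition~\ref{p:quasi}, $K$ is a quotient of $\widehat H$, and we regard its characters as characters of $\widehat H$. Let $A=G/KC_G(K)\leqslant\Out H$.

\begin{lemma}\label{l:diag} We have $C_G(K)=Z(G)$, and $A$ consists of diagonal automorphisms.
\end{lemma}

\begin{prf} By Lemma~\ref{l:T}(2), every irreducible character of $K$ of degree $D$ extends to $G$. So $A$ is diagonal by Lemma~\ref{l:T}(3). Every $\lambda\in\Irr(Z(K))$ lies under such a character, and $C_G(K)$ acts by scalars in the extension. Hence the subgroup $[C_G(K),G]$ of $Z(K)$ lies in the kernel of every $\lambda$. The lemma is proved.
\end{prf}

If $A=1$, then $G=KZ(G)$ and $\cd(G)=\cd(K)$. If also $Z(K)=1$, then $G=H\times Z(G)$. In particular, this is so for $d=1$.

Let $d>1$ and $s\in H_0^*$. Then $D(s)\in\cd(G)$. A character of $G$ of this degree lies over a character $\chi'$ of $K$ of $p'$-degree, that is, over a semisimple character in some series $\mathcal E(s')$. So $D(s)=\rho D(s')$, or
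\begin{equation}\label{e:rho}
P_{s'}(q)/P_s(q)=\rho\,a(s)/a(s').
\end{equation}
Here $\rho$ divides $|A|$ and is a multiple of the length of the $A$-orbit of $\chi'$. If $A$ is cyclic, then $\rho$ is equal to this length and divides $a(s')$. The stabilizer of $\chi'$ in the group of outer diagonal automorphisms has order $d/a(s')$. So $|A|$ divides $\rho d/a(s')$, and therefore
\begin{equation}\label{e:ord}
\text{if }P_{s'}(q)=P_s(q),\text{ then $|A|$ divides $d/a(s)$.}
\end{equation}

\begin{prop}\label{p:lin} Let $H=PSL_n^\varepsilon(q)$. Then $Z(K)=1$. Moreover, $A=1$, or $H$ is special and $|A|=2$.
\end{prop}

\begin{prf} We may assume that $d>1$. The group $A$ is cyclic, so the number (\ref{e:rho}) is a quotient of two divisors of $d$. Let $\ell$ be a prime divisor of $d$, and put $L=d_\ell$ and $m=n/L$. If $q\leqslant5$, then $L\leqslant5$ and $m$ is large. In that case all cycles used below have length at least $5$. So Lemma~\ref{l:A} always applies.

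We first bound $A$. Choose $s$ of determinant $1$ with distinct eigenvalues as follows. If $m\neq2$, let $\Lambda=B(m,(-1)^{(L-1)m})$. If $m=2$, let $\Lambda=B(1,\nu)\cup B(1,\nu^{-1})$, where $\nu$ generates $Z$. Then $L$ divides $a(s)$. If case $1)$ of Lemma~\ref{l:A} holds for (\ref{e:rho}), then $\ell$ does not divide $|A|$ by (\ref{e:ord}).

Case $2)$ requires a cycle of length $2$ and the equality $d=|Z|$. By (\ref{e:block}), such a cycle occurs only if $\ell=2$ and either $m=1$ or $m=L=2$. The latter is impossible, since then $d=2$ while $q$ is large. So $n=L=|Z|$, and $H$ is special. For special $H$ we repeat the construction for $m=2$ with $n/2$ in place of $L$. The element $s$ has two cycles of length $n/2\geqslant4$, and $n/2$ divides $a(s)$. So $|A|\leqslant2$ by Lemma~\ref{l:A} and (\ref{e:ord}).

Suppose that $H$ is special, $|A|=2$ and $Z(K)\neq1$. Take $s$ with $\Lambda=Z$. Then $\det s=-1$, so $\mathcal E(s)\subseteq\Irr(K)$. Also $a(s)=n$. Hence $G$ has the degree $2D(s)$, which must be equal to $D(s')$ for some $s'\in H_0^*$. By Lemma~\ref{l:A}, the element $s'$ has $n$ distinct eigenvalues in $Z$. Then $\det s'=-1\notin Z^d$, a contradiction.

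It remains to consider the case where $A=1$ and $\ell$ divides $|Z(K)|$. Let $\mu\in Z$ have order $\ell$ modulo $Z^d$. For every $s$ with $\det s=\mu$ we have $D(s)\in\cd(K)=\cd(H)$. So there is $s'\in H_0^*$ with
$$P_{s'}(q)/P_s(q)=a(s)/a(s').$$
We choose $s$ as a disjoint union of blocks. In case $1)$ of Lemma~\ref{l:A} we have $a(s')=a(s)$, so $s'$ is also a disjoint union of blocks and has the same cycle lengths as $s$.

Let $\ell$ not divide $m$. Take $\Lambda=B(m,\nu)$, where $\nu=(-1)^{(L-1)m}\mu$. The order $o$ of $\nu$ in $Z/Z^L$ equals $\ell$ if $\ell$ is odd. If $\ell=2$, then $o=2$ for $-1\in Z^L$ and $o=1$ otherwise. Cycles of length $2$ occur only if $m=1$, $\ell=2$ and $-1\in Z^L$, and then $d=L<|Z|$. So case $1)$ holds, and $s'$ has $L/o$ cycles of length $mo$. For a block $B(k,\nu')$ of $s'$, the order of $\nu'$ in $Z/Z^L$ is a power of $\ell$ dividing $mo$, and it is at least $o$ by the number of cycles. So this order is $o$, and the block is unique. It follows that $\det s'$ has order $\ell$ in $Z/Z^L$, contrary to $s'\in H_0^*$.

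Let $\ell$ divide $m$. Put $k_2=1$ if $q>5$ and $k_2=7$ otherwise, and put $k_1=m-k_2$. Both numbers are prime to $\ell$. Take $\Lambda=B(k_1,\mu)\cup B(k_2,1)$. It has $L/\ell$ cycles of length $\ell k_1$ and $L$ cycles of length $k_2$, and $\det s=\mu$. Case $2)$ would require $\ell=m=2$ and $|Z|=d=L$. Then $s'$ would have $L+1$ distinct eigenvalues in $Z$, which is impossible. So case $1)$ holds. As above, the cycles of $s'$ of length $k_2$ form a block $B(k_2,\nu_2)$ with $\nu_2\in Z^L$. The other cycles form a block $B(k_1,\nu_1)$ with $\nu_1$ of order $\ell$ modulo $Z^L$. So $\det s'=\nu_1\nu_2\notin Z^L$, a contradiction. The proposition is proved.
\end{prf}

\begin{prop}\label{p:orth} Let $H$ be symplectic or orthogonal. Then $A=1$ and $Z(K)=1$.
\end{prop}

\begin{prf} We may assume that $q$ is odd. Let $H=PSp_{2n}(q)$. Exactly one of the numbers $(q^n\pm1)/2$ is a degree of $G$. By Lemma~\ref{l:small}(2), a character of this degree is irreducible on $K$, and this forces $A=1$. Then $K\neq Sp_{2n}(q)$, since the latter group has both degrees.

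Let $H$ be orthogonal, and put $m=[n/2]$. Take a balanced $s\in H_0^*$. The number (\ref{e:rho}) is a power of $2$ between $1$ and $16$. So Lemma~\ref{l:B} and (\ref{e:ord}) give $A=1$.

Suppose that $Z(K)\neq1$. Then there is a coset of order $2$ in $H^*/H_0^*$ such that for each semisimple $s$ in it we have
\begin{equation}\label{e:eq}
a(s)P_s(q)=a(s')P_{s'}(q)\quad\text{for some }s'\in H_0^*.
\end{equation}

Let $d=2$, so that the coset is given by $\eta=-1$. We choose $s$ in it such that the classical part of $R(s)$ is $Sp_{2m}(q^2)$ or $SO^-_{2m}(q^2)$. A balanced element has this property, unless $H=P\Omega^\delta_{2n}(q)$ with $n$ odd. In that case we take the orthogonal sum of a balanced similarity of a $4m$-dimensional space of minus type, with nonsquare multiplier, and a proper similarity of a plane of type $-\delta$ with the same multiplier. Then $N(s)$ is $2m^2$ in the symplectic case and $2m(m-1)$ in the orthogonal case.

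By (\ref{e:eq}) and Lemma~\ref{l:zs}, $\Phi_{4m}$ divides $P_{s'}$. Since $\eta(s')=1$, the group $R(s')$ has a symplectic or orthogonal factor over $GF(q)$ of rank at least $2m$, or a factor $GU_j(q^k)$ with $jk=2m$ and $k$ even. In the first case $N(s')\geqslant2N(s)$. In the second case $N(s')\leqslant m(m-1)+1$ for $H=\Omega_{2n+1}(q)$, and $N(s')\leqslant m(m-1)$ for $H=P\Omega^\delta_{2n}(q)$. So $|N(s')-N(s)|\geqslant m^2/2$. Both groups have at most two factors, so $P_{s'}(q)/P_s(q)$ lies within a bounded factor of $q^{N(s')-N(s)}$. This contradicts (\ref{e:eq}) for large $H$.

Let $d=4$, and take a balanced $s$ in the coset. By (\ref{e:eq}) and Lemma~\ref{l:B}, we have $P_{s'}=P_s$ and $a(s')=4$, and $s'$ is balanced. Here $\eta(s)=1$ if $n$ is odd, because $H^*/H_0^*$ is then cyclic. For a balanced element with $\eta=1$, the two eigenspaces of dimension $2m$ have the same sign $\alpha$, since $d=4$. By Witt's theorem, $\alpha$ determines the element up to conjugacy in $GO_{2n}^\delta(q)$. So $\alpha$ also determines whether the element lies in $H_0^*$.

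If $\eta(s)=1$, then $s$ and $s'$ have opposite signs $\alpha$, and $P_s\neq P_{s'}$. If $\eta(s)=-1$, then $n=2m$, the classical part of $R(s)$ is $SO^+_{2m}(q^2)$, and $\Phi_{4m-4}$ divides $P_s$. For $m\geqslant3$ this polynomial does not divide $P_{s'}$. For $m=2$ we have $-1\in\Omega_4^+(q)$, so $s'$ has sign $+$ and $P_{s'}(t)=(t^2-1)^4$, which is not divisible by $\Phi_4$. In all cases we have a contradiction. The proposition is proved.
\end{prf}

\begin{theorem}\label{t:main} There is a constant $C_0$ with the following property. Let $H$ be a finite simple classical group whose algebraic group has rank at least $3$, and let $|H|>C_0$. A finite group $G$ satisfies $\cd(G)=\cd(H)$ if and only if one of the following holds:
\begin{itemize}
\item[$1)$] $G$ is the direct product of $H$ and an abelian group;
\item[$2)$] $H$ is special, $G'\simeq H$ and $G/Z(G)\simeq H.2$.
\end{itemize}
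\end{theorem}

\begin{prf} Necessity follows from Lemma~\ref{l:diag} and Propositions \ref{p:quasi}, \ref{p:lin} and \ref{p:orth}. Sufficiency is clear in case $1)$. In case $2)$ the group $G$ embeds in $H.2\times G/G'$ and, together with the central factor $G/G'$, generates this product. So $\cd(G)=\cd(H.2)$, and Theorem~\ref{t:ex} applies. The theorem is proved.
\end{prf}

Huppert's conjecture holds for alternating groups \cite{BTZ}, for exceptional groups of Lie type \cite{TV2}, and, for large $q$, for $PSL_2(q)$ \cite{Hup}, $PSL_3^\pm(q)$ \cite{Wak1} and $PSp_4(q)$ \cite{Wak2}. Combining these results with Theorems \ref{t:ex} and \ref{t:main} and the classification of finite simple groups, we obtain the following statement.

\begin{cor}\label{c:all} Let $H$ be a finite nonabelian simple group of sufficiently large order. Huppert's conjecture holds for $H$ if and only if $H$ is not special. In every case, a finite group $G$ with $\cd(G)=\cd(H)$ has $G'\simeq H$ and $|G:G'Z(G)|\leqslant2$.
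\end{cor}

If $q$ is a prime power and $q-\varepsilon$ is a power of $2$, then $q$ is $9$, a Fermat prime or a Mersenne prime. This gives our last statement.

\begin{cor} Huppert's conjecture fails for only finitely many simple groups if and only if there are only finitely many Fermat primes and Mersenne primes.
\end{cor}

\end{document}
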